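\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,mathrsfs,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{construction}[proposition]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\bA}{\mathbf A}\newcommand{\bH}{\mathbf H}
\newcommand{\dC}{\mathbb C}\newcommand{\dQ}{\mathbb Q}\newcommand{\dR}{\mathbb R}
\newcommand{\dN}{\mathbb N}\newcommand{\dV}{\mathbb V}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
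\newcommand{\fD}{\mathfrak D}\newcommand{\sS}{\mathscr S}\newcommand{\sO}{\mathscr O}
\newcommand{\rH}{\mathrm H}\newcommand{\rM}{\mathrm M}\newcommand{\rU}{\mathrm U}
\newcommand{\RG}{\mathrm R\Gamma}\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\SC}{SC}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Numerical modularity of special cycles for general weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a totally real field other than $\dQ$, we prove Liu's conjecture on the modularity of motivic generating functions modulo numerical equivalence, in every rank, codimension, weight and level. We also obtain a numerical Gross--Kohnen--Zagier theorem for general weights over orthogonal Shimura curves.
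\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1987, Gross, Kohnen and Zagier \cite{GKZ87} found, by computing heights, that Heegner points of different discriminants are related to each other in the same way as the coefficients of a modular form. Borcherds \cite{Bor99} later explained these relations by producing rational functions. Through the work of Kudla, W.~Zhang, Yuan--Zhang--Zhang, Bruinier--Raum and Raum \cite{Kud97,Zha09,YZZ09,BR15,Rau26}, this grew into the modularity of special cycles in Chow groups, on which arithmetic theta lifting rests. This article treats the same problem for \emph{cycles with coefficients}.

Let $E/F$ be a CM extension. In \cite{Liu26a,Liu26b}, Liu sets up a theory of arithmetic theta lifting for general weights. To a weight $\lambda$ he attaches a relative motive $\rM_\lambda$ over a unitary Shimura variety $X_L$ of dimension $m-1$, and a formal series $Z^\lambda(\phi^\infty)_L$ of genus $r$ with coefficients in the motivic cohomology $\rH^{2r}(X_L,\rM_\lambda(r))$. He conjectures that this series is modular \cite[Conjecture~1.1]{Liu26b}. Without modularity the theta lift is not defined, so the inner product formula relating its height to $L'(1/2,\pi)$ cannot be stated. For nontrivial weights, the following was known.
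\begin{itemize}
\item The series is modular in Betti cohomology \cite{FM06,Liu26a}. This does not see heights; over a proper curve, the cohomology group in question is zero.
\item For $r=1$ and $m=2$, the height pairing of two such series is modular for Schwartz functions in a certain subspace \cite[Theorem~1.5]{Liu26b}. The proof computes local heights at all places, the archimedean ones being the subject of \cite{Liu26a}.
\item For the orthogonal analogue over classical modular curves, Du \cite{Du26} has proved modularity in Chow groups, after earlier work including \cite{Xue10,Qiu21,BEY21}. His proof uses Kummer surfaces of products of elliptic curves, and so is tied to $F=\dQ$.
\end{itemize}

We prove the conjecture, for $F\neq\dQ$, modulo what we call \emph{null classes}. Roughly, a class is null if it can be trivialized in all $\ell$-adic and Hodge realizations at once, in such a way that the value of the trivialization on each special class comes from an algebraic number (Definition~\ref{de:null}). By the product formula, null classes are orthogonal to special classes under the height pairing. This is the sense in which our results are numerical. The article is arranged as follows.
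\begin{itemize}
\item In \S\ref{ss:2}, we define logarithms of divisors with coefficients, and their values modulo algebraic numbers.
\item In \S\ref{ss:3} and \S\ref{ss:4}, we prove a reciprocity law over orthogonal Shimura varieties of large dimension, and deduce modularity in genus one.
\item In \S\ref{ss:5}, we relate logarithms to motivic cohomology and to Beilinson's height pairing.
\item In \S\ref{ss:6} and \S\ref{ss:7}, we treat unitary Shimura varieties in every genus.
\end{itemize}

We now state the main results. Throughout, $F\neq\dQ$.

\begin{theorem}[Theorem~\ref{th:unitary}]\label{th:intro}
For all $m,r\geq1$, every $r$-balanced weight $\lambda$, every neat level $L$ and every $L$-invariant Schwartz function $\phi^\infty$, the series $Z^\lambda(\phi^\infty)_L$ is a holomorphic vector-valued hermitian modular form with coefficients in
\[
\rH^{2r}(X_L,\rM_\lambda(r))_\dC\big/\{\text{null classes}\}.
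\]
\end{theorem}

Thus motivic arithmetic theta lifts exist in a group through which heights of special classes factor. For $r=1$ and $m=2$, Liu's inner product formula then holds for these lifts, for all test vectors and with no hypothesis (Corollary~\ref{co:aipf}). In the orthogonal case, for which \cite{Liu26a} has only an archimedean theory, we obtain the following.

\begin{theorem}[Theorem~\ref{th:genus_one}, Corollary~\ref{co:gkz}]
Consider the tower of orthogonal Shimura curves attached to a ternary quadratic space $V$ over $F$, and a nonzero weight $b=(b_v)_v$. Let $\overline\SC_b$ be the space spanned, modulo null divisors, by the CM divisors $D_t(\phi^\infty)$ with coefficients of weight $b$, for all discriminants and all levels. Then
\begin{itemize}
\item the height pairing factors through $\overline\SC_b$;
\item $\sum_tD_t(\phi^\infty)q^t$ is a Hilbert cusp form of weight $(b_v+3/2)_v$ with coefficients in $\overline\SC_b$;
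\item $\overline\SC_b$ is an admissible, semisimple and multiplicity free representation of $\SO(V)(\bA_F^\infty)$.
\end{itemize}
\end{theorem}

We do \emph{not} prove Liu's conjecture in motivic cohomology itself. Null classes have trivial Abel--Jacobi invariants, so they are expected to vanish, but we cannot construct the required rational equivalences.

The proofs compute no local height, which is why ramification plays no role. On an orthogonal Shimura variety of large dimension, a homologically trivial divisor with coefficients has a logarithm in every realization. We pair this logarithm with a tensor product of special vectors. The result, taken modulo algebraic numbers, is constant along the special subvariety on which the vectors live. The key point is that these constants assemble into a multilinear form on the whole quadratic space, invariant under an arithmetic group. In odd degree such a form is zero, and even degrees are reduced to odd ones.

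Several steps adapt known ideas. Enlarging the space and dividing by theta series comes from \cite{YZZ09}. The induction on the genus follows \cite{Zha09}, and for $r\geq2$ we use the convergence theorem of the preprint \cite{Rau26}. The archimedean component of our reciprocity law is a statement of the type conjectured by Gross and Zagier for higher Green functions \cite{GZ86}. In that context, the passage to larger orthogonal Shimura varieties is due to Viazovska \cite{Via11} and Bruinier--Ehlen--Yang \cite{BEY21}; see also \cite{Li23,BLY22}. What we need here is that \emph{one} algebraic number governs all places.

\subsubsection*{Notation}
\begin{itemize}
\item $F\neq\dQ$ is a totally real subfield of $\Qb\subseteq\dC$, and $v_0$ is the resulting real place. Varieties and points are over $\Qb$ unless we say otherwise.
\item For $b=(b_v)_v\in\dN^{\Hom(F,\dR)}$, put $|b|=\sum_vb_v$. For a vector $x$ in a quadratic space over $F$, $[x^{\otimes b}]$ is the harmonic (that is, traceless) part of $\bigotimes_vx_v^{\otimes b_v}$.
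\item Weil representations are taken with respect to the standard additive character and are denoted by $\omega$.
\end{itemize}

\section{Logarithms of divisors with coefficients}\label{ss:2}

In this section we work only with realizations.

\begin{notation}
A \emph{system} $\cU$ on a variety $S$ consists of a lisse $\dQ_\ell$-sheaf $\cU_\ell$ for every $\ell$ on a model $S_K$ over a number field, and a polarizable variation $\cU_\sigma$ of rational Hodge structure on $S_\sigma$ for every $\sigma\colon K\to\dC$. Put
\[
\bH^i(S,\cU)\coloneqq\varinjlim_K\Big(\prod_\ell\rH^i_{\rm cont}(S_K,\cU_\ell)\times\prod_\sigma\rH^i_{\rm hs}(S_\sigma,\cU_\sigma)\Big)\otimes_\dQ\dC,
\]
where $\rH_{\rm hs}$ is absolute Hodge cohomology. We also allow $\dC$-linear combinations of morphisms of systems, and the direct summands that they cut out. Elements of $\dC=\dQ\otimes\dC\subseteq\bH^0(\pt,\dQ)$ are called \emph{scalars}. An invertible function on $S$ has a Kummer class in $\bH^1(S,\dQ(1))$, and we put
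\[
\cK\coloneqq\bH^1(\pt,\dQ(1))\big/(\Qb^\times\otimes\dC).
\]
\end{notation}

We recall restriction to tangential base points, for which we refer to \cite[\S15]{Del89} and, for admissible variations, to \cite{Kas86}.

\begin{construction}\label{co:sharp}
Let $S$ be smooth, $B=\bigcup_jB_j$ a strict normal crossings divisor, and $\cU$ a system on $S$. Take $\xi\in\bH^1(S\setminus B,\cU(1))$, with residues $\rho_j\in\bH^0(B_j,\cU)$. Let $f\colon Y\to S$ be a morphism with $Y$ smooth and connected, and put $J=\{j\mid f(Y)\subseteq B_j\}$. For each $j$ choose a nonzero rational section $s_j$ of $f^*\sO(B_j)$, equal to the pullback of the canonical section if $j\notin J$. Let $Y^\circ$ be the complement of all $\dv(s_j)$.

In each realization, $\xi$ is given by extensions with unipotent monodromy along $B$. These specialize to the torus bundle $\prod_{j\in J}(\sO(B_j)\setminus0)$ over the open stratum of $\bigcap_{j\in J}B_j$. Pulling back along $(f,(s_j)_{j\in J})$ gives
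\[
f^\sharp\xi\in\bH^1(Y^\circ,f^*\cU(1)).
\]
This class has the following standard properties.
\begin{enumerate}
\item[(a)] Its divisor of residues is $\sum_j\dv(s_j)\cdot f^*\rho_j$.
\item[(b)] Replacing $s_j$ by $us_j$, for $j\in J$, adds $u\cup f^*\rho_j$ to it.
\item[(c)] If $g\colon C\to Y$ sends the generic point of a smooth curve into $Y^\circ$, then $g^*f^\sharp\xi=(fg)^\sharp\xi$. If $Y$ is a curve and $y\in Y$, then $y^\sharp f^\sharp\xi=f(y)^\sharp\xi$. In both formulae, the right side is formed with the induced choice of sections.
\end{enumerate}
Suppose that $z\in S$ and $e\in\bH^0(z,\cU^\vee)$ are such that $\langle\rho_j(z),e\rangle$ is a scalar whenever $z\in B_j$. By (b), the class
\[
\kappa_z(\xi,e)\coloneqq\langle z^\sharp\xi,e\rangle\in\cK
\]
does not depend on any choice.
\end{construction}

\begin{lem}\label{le:constant}
Let $f\colon T\to S$ be a morphism with $T$ projective and connected, and let $e\in\bH^0(T,f^*\cU^\vee)$. Suppose that $\langle\rho_j,e\rangle$ is a scalar at every point of $f^{-1}B_j$, for every $j$. Then $y\mapsto\kappa_{f(y)}(\xi,e(y))$ is constant on $T$.
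\end{lem}

\begin{proof}
Two points of $T$ are joined by a chain of curves, so we may assume that $T$ is a smooth projective curve. Put $\eta=\langle f^\sharp\xi,e\rangle\in\bH^1(T^\circ,\dQ(1))$. By (a), its residues form a divisor $\Delta$ with coefficients in $\dC$. As $\Delta$ is a boundary, its class in $\rH^2_{\rm cont}(T_K,\dQ_\ell(1))\otimes\dC$ is zero for large $K$. The group $\Pic(T_K)$ is finitely generated, so $\Pic(T_K)\otimes\dQ$ injects into $\rH^2_{\rm cont}(T_K,\dQ_\ell(1))$. Hence $\Delta=\dv(u)$ with $u\in\Qb(T)^\times\otimes\dC$.

Now $\eta-u$ has no residues and extends to $T$. The geometric cohomology $\rH^1(T,\dQ(1))$ is pure of weight $-1$, so it has neither Galois invariants nor Hodge classes. Thus $\eta=u+c$ with $c\in\bH^1(\pt,\dQ(1))$. For every $y\in T$, the element $y^\sharp u$ is a leading coefficient of $u$, and lies in $\Qb^\times\otimes\dC$. By (c), $\kappa_{f(y)}(\xi,e(y))$ is the class of $c$.
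\end{proof}

\begin{definition}
Let $X$ be smooth and projective. A \emph{divisor with coefficients} in $\cU$ is a finite sum $D=\sum_i(Z_i,e_i)$, where $Z_i$ is smooth, $Z_i\to X$ is finite unramified of codimension one, and $e_i\in\bH^0(Z_i,\cU)$. A \emph{logarithm} of $D$ is an element $\xi\in\bH^1(X\setminus|D|,\cU(1))$ whose boundary is the class of $D$ with support in $|D|$. For $z\in X$, we call $e\in\bH^0(z,\cU^\vee)$ \emph{admissible} if $\langle e_i(z'),e\rangle$ is a scalar for every $i$ and every $z'\in Z_i$ above $z$.
\end{definition}

Let $\pi\colon S\to X$ be a log resolution of $|D|$, and $B=\pi^{-1}|D|$. \'Etale locally, the branches of $D$ have equations $g_i$ with $\dv(\pi^*g_i)=\sum_jn_{ij}B_j$. The residues of $\pi^*\xi$ are then
\begin{equation}\label{eq:residue}
\rho_j=\sum_in_{ij}e_i.
\end{equation}
So for admissible $e$ we may define $\kappa_z(\xi,e)\coloneqq\kappa_{\tilde z}(\pi^*\xi,e)$ with $\tilde z\in\pi^{-1}(z)$. The fibre $\pi^{-1}(z)$ is connected, so this is independent of $\tilde z$ by Lemma~\ref{le:constant}. By (c), it can be computed after pullback to any smooth curve through $z$ that is not contained in $|D|$. In particular, it is independent of $\pi$.

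\begin{proposition}\label{pr:log}
Let $\xi$ be a logarithm of $D$, and let $f\colon Y\to X$ be a morphism with $Y$ smooth, projective and connected.
\begin{enumerate}
\item If $e\in\bH^0(Y,f^*\cU^\vee)$ is admissible at every point, then $y\mapsto\kappa_{f(y)}(\xi,e(y))$ is constant.
\item Let $p\colon f^*\cU\to\cU'$ be a morphism. Suppose that, locally on $Y$, every branch $(Z_i,e_i)$ of $D$ either is transversal to $f$, or contains the image of $Y$ and satisfies $p(e_i)=0$. Let $f^\sharp D$ be the sum of $(f^{-1}Z_i,p(e_i))$ over the transversal branches. Then $f^\sharp D$ has a logarithm $\xi'$ such that
\[
\kappa_y(\xi',e)=\kappa_{f(y)}(\xi,p^\vee e)
\]
whenever $p^\vee e$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), apply Lemma~\ref{le:constant} to $T=Y\times_XS$, which is connected because $\pi$ is proper with connected fibres.

For (2), note that a rational point of a smooth variety over any field lifts along a proper birational morphism (Nishimura's lemma). Applied over $\Qb(Y)$, this gives a lift $\tilde f$ of $f$ to $S$, defined outside a subset of codimension at least two. Put $\xi'=p(\tilde f^\sharp\pi^*\xi)$. By (a) and \eqref{eq:residue}, its residue along a prime divisor $P$ of $Y$ is
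\[
\sum_ip(e_i)\sum_jn_{ij}\ord_P(s_j).
\]
Only transversal branches contribute. For such a branch, $n_{ij}=0$ for $j\in J$, and the inner sum is $\ord_P(f^*g_i)$. By purity, $\xi'$ extends to a logarithm of $f^\sharp D$. The last formula follows from (c), applied to a curve through $y$ whose generic point lies in $Y^\circ$.
\end{proof}

\section{Reciprocity law and modularity in genus one}\label{ss:3}

Let $V$ be a quadratic space over $F$ of dimension $d\geq3$, of signature $(d-2,2)$ at $v_0$ and positive definite at the other real places. Put $Q(x)=\frac12(x,x)$ and $V^\infty=V\otimes_F\bA_F^\infty$. We consider two cases.
\begin{itemize}
\item In the \emph{orthogonal case}, $H=\SO(V)$.
\item In the \emph{unitary case}, $V$ underlies a hermitian space over a CM extension $E/F$, $H=\rU(V)$, and subspaces of $V$ are understood to be $E$-subspaces.
\end{itemize}
Let $X=X_L$ be the Shimura variety of $H$ of neat level $L$, with symmetric domain $\fD$ as in \cite[\S2, \S3]{Liu26a}. It is smooth, and it is projective since $F\neq\dQ$. Its connected components have the form $\Gamma\backslash\fD^+$. We call a subspace $W\subseteq V$ \emph{positive} if it is positive definite at $v_0$. Such a subspace defines a connected \emph{special subvariety}
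\[
Z_W=\Gamma_W\backslash\fD^+_W\longrightarrow\Gamma\backslash\fD^+,
\]
where $\fD^+_W$ is the locus perpendicular to $W$ and $\Gamma_W$ is the pointwise stabilizer of $W$. This morphism is finite, unramified and defined over $\Qb$.

By the theorem on conjugation of Shimura varieties \cite{MS82}, each conjugate of $X$ is the Shimura variety of a space with the same finite adelic completion, which is indefinite at one real place. This identification respects special subvarieties and their vectors. Therefore $V$, viewed as a $\dQ$-vector space, defines a system $\cV$ on $X$ with an $F$-action and an $F$-valued symmetric pairing, and each $w\in W$ defines a section of $\cV$ over $Z_W$. We identify $\cV$ with its dual by $\Tr_{F/\dQ}(\;,\;)$. For $a\in F$, let $q_a$ be the section of $\cV^{\otimes2}$ corresponding to $\Tr_{F/\dQ}a(\;,\;)$.

\begin{definition}\label{de:special}
A \emph{special tensor} over $Z_W$ is a section of $\cV^{\otimes k}$ that is a $\dC$-linear combination of permuted tensor products of vectors $w\in W$ and sections $q_a$. Special tensors at a point $z$ are the values of these at points above $z$. A \emph{special divisor} is a sum $D=\sum_i(Z_{W_i},e_i)$ with each $W_i$ a line and each $e_i$ special. We call $D$ \emph{null} if it has a logarithm $\xi$ such that $\kappa_z(\xi,e)=0$ for every point $z$ and every special tensor $e$ at $z$.
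\end{definition}

The rational vectors perpendicular to a given point of $\fD$ form a positive subspace. Hence two special tensors at the same point pair to a scalar, and the definition makes sense. Null divisors form a vector space. They are stable under Hecke translation, and under pullback and trace along changes of level. So a divisor is null if and only if its pullback to a smaller level is.

The following reciprocity law is proved in \S\ref{ss:4}.

\begin{theorem}\label{th:reciprocity}
In the orthogonal case, let $k$ be odd and suppose that $d\geq4k+2$. Then every special divisor with coefficients in $\cV^{\otimes k}$ whose class in $\rH^2(X(\dC),V^{\otimes k})\otimes_\dQ\dC$ vanishes is null.
\end{theorem}

Take a nonzero weight $b=(b_v)_v$. Let $\cU_b$ be the summand of $\cV^{\otimes|b|}\otimes\dC$ formed by the tensors that are symmetric, harmonic and of degree $b_v$ at each $v$. For $t\in F$ totally positive and $\phi^\infty\in\sS(V^\infty)^L$, let $D_t(\phi^\infty)$ be the special divisor with coefficients in $\cU_b$ whose pullback to $\fD\times\{h\}$, for $h\in H(\bA_F^\infty)$, is
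\begin{equation}\label{eq:divisor}
\sum_{x\in V,\;Q(x)=t}\phi^\infty(h^{-1}x)\cdot(\fD_x,[x^{\otimes b}]).
\end{equation}

\begin{theorem}\label{th:genus_one}
In both cases, let $l$ be a linear functional on the space of special divisors of all levels with coefficients in $\cU_b$, vanishing on null divisors. Then
\[
f_{\phi^\infty}\coloneqq\sum_tl(D_t(\phi^\infty))q^t
\]
is a Hilbert cusp form of weight $(b_v+d/2)_v$, and $\phi^\infty\mapsto f_{\phi^\infty}$ is equivariant under $\Mp_2(\bA_F^\infty)$.
\end{theorem}

We need a lemma, which will serve again in higher genus. By a \emph{formal series} we mean a sum $\sum_Tc(T)q^T$ over the totally positive semidefinite elements of a lattice of symmetric or hermitian matrices. Scalar formal series form an integral domain.

\begin{lem}\label{le:division}
Let $f$ be a formal series. Suppose that for every point $\tau_0$ of the upper half space there is a scalar-valued holomorphic modular form $\Delta$ such that $\Delta(\tau_0)\neq0$ and $\Delta f$ is the expansion of a holomorphic modular form. Then $f$ is the expansion of a holomorphic modular form.
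\end{lem}

\begin{proof}
The meromorphic quotients $(\Delta f)/\Delta$ agree for different $\Delta$, so they define a holomorphic function $g$, which is modular. By the Koecher principle, its expansion is a formal series. From $\Delta g=\Delta f$ we get $g=f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:genus_one}]
Let $U$ be a totally positive definite quadratic space over $F$ of large dimension, and put $V'=V\oplus U$. Let $i\colon X\to X'$ be the morphism to the \emph{orthogonal} Shimura variety of $V'$, at sufficiently small levels. If $|b|$ is odd, put $P=1$. If $|b|$ is even, let $P$ be a nonzero linear form on $U\otimes_{F,v_0}\dR$. Let $b'$ be obtained from $b$ by adding $\deg P$ at $v_0$. Then $|b'|$ is odd.

If $h$ is a harmonic polynomial on $V$, then $hP$ is harmonic on $V'$. Let $p\colon i^*\cU'_{b'}\to\cU_b$ be the adjoint of $h\mapsto hP$. It satisfies
\begin{equation}\label{eq:p}
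p([(x+u)^{\otimes b'}])=P(u)[x^{\otimes b}],\qquad x\in V,\ u\in U.
\end{equation}
The map $p^\vee$ preserves special tensors. Indeed, vectors of $U$ are special along $X$, and the tensor $q_a$ of $V$ is the difference of those of $V'$ and $U$.

If $x\neq0$, then $\fD'_{x+u}$ meets $\fD$ transversally along $\fD_x$, which may be empty. If $x=0$, it contains $\fD$. In that case its coefficient, a multiple of $[u^{\otimes b'}]$, is killed by $p$ because $b\neq0$. So Proposition~\ref{pr:log}(2) applies, and $i^\sharp$ sends null divisors to null divisors. By Theorem~\ref{th:reciprocity}, the functional $l\circ i^\sharp$ factors through the Betti cohomology of $X'$.

By the theorem of Funke and Millson \cite{FM06}, in the form of \cite[Proposition~2.8]{Liu26a}, the Betti classes of the divisors $D'_t(\phi')$ on $X'$ are the coefficients of a holomorphic modular form of weight $(b'_v+\dim V'/2)_v$. Being the class of a theta series, this form depends equivariantly on $\phi'$. On the other hand, \eqref{eq:divisor} and \eqref{eq:p} give
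\[
\sum_tl(i^\sharp D'_t(\phi^\infty\otimes\phi_U))q^t=f_{\phi^\infty}\cdot\theta_{\phi_U},\qquad
\theta_{\phi_U}=\sum_{u\in U}\phi_U(u)P(u)q^{Q(u)}.
\]
The forms $\theta_{\phi_U}$ have no common zero: take for $\phi_U$ the characteristic function of $u_0+N\Lambda$, with $P(u_0)\neq0$ and $\Lambda$ a lattice, and let $N\to\infty$. By Lemma~\ref{le:division}, $f_{\phi^\infty}$ is a modular form. Dividing the transformation law of the product under $\SL_2(F)$ by that of $\theta_{\phi_U}$ gives the weight and the equivariance. The constant term of $f_{\phi^\infty}$ vanishes for every $\phi^\infty$, so these forms are cuspidal.
\end{proof}

For the rest of this section, suppose that we are in the orthogonal case with $d=3$.

\begin{remark}\label{re:brylinski}
We recall the height pairing \cite{Bry89}; see \cite[\S5]{Liu26a} for the archimedean places. Let $D$ and $(z,e)$ be special divisors with coefficients in $\cU_b$, defined over $K$, and fix a local parameter at $z$ over $K$. At each place $w$ of $K$, the divisor $D$ has a unique local logarithm $\xi_w$, taken in the real Hodge realization if $w$ is infinite and in an $\ell$-adic one with $w\nmid\ell$ otherwise. (At finite places, this is due to the purity of $\rH^1(X,\cU_b)$ \cite{Car86,Bla06}.) The local height at $w$ is, up to a sign independent of $w$, the image of $\langle z^\sharp\xi_w,e\rangle$ under the linear extension of $\log|\cdot|_w$.

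If $D$ is null, these elements are all localizations of one $\alpha\in K^\times\otimes\dC$, after enlarging $K$. The global height is then $\pm\sum_w\log|\alpha|_w=0$, whether or not $z$ lies in $|D|$.
\end{remark}

\begin{corollary}\label{co:gkz}
Let $\overline\SC_b$ be the span of all $D_t(\phi^\infty)$ modulo null divisors, in the limit over $L$. It is an admissible representation of $H(\bA_F^\infty)$, and a direct sum of pairwise nonisomorphic irreducible representations $\pi$. In particular, if $\dim\pi^L=1$, then the $\pi$-components of the divisors $D_t(\phi^\infty)$ of level $L$ all lie on one line.
\end{corollary}

\begin{proof}
By Waldspurger \cite{Wal80,Wal91}, the space of holomorphic cusp forms of weight $(b_v+3/2)_v$ is a multiplicity free sum of irreducible representations $\sigma$ of $\Mp_2(\bA_F^\infty)$. Since $b\neq0$, it contains no unary theta series. So each $\sigma$ corresponds to a Hilbert cusp form of weight $(2b_v+2)_v$ with trivial central character, and is tempered \cite{Bla06}.

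Theorem~\ref{th:genus_one} gives a map $\sS(V^\infty)\to\bigoplus_\sigma\sigma\otimes\overline\SC_b$, equivariant for both groups, whose Fourier coefficients span $\overline\SC_b$. Hence $\overline\SC_b$ is a quotient of $\bigoplus_\sigma\Theta(\sigma)$, where $\Theta(\sigma)$ is the full theta lift to $H(\bA_F^\infty)$. For tempered $\sigma$, this lift is zero or irreducible, and it determines $\sigma$ when it is nonzero \cite{GS12,GT16}. Finally, if $\Theta(\sigma)^L\neq0$, then the conductor of the Hilbert cusp form is bounded in terms of $L$. This gives admissibility.
\end{proof}

\section{Proof of Theorem~\ref{th:reciprocity}}\label{ss:4}

We keep the assumptions of the theorem. Let $V^k_+\subseteq V^k$ be the set of tuples that span a positive subspace. We begin with a piece of linear algebra.

\begin{lem}\label{le:extension}
Let $\kappa$ be a map from $V^k_+$ to a $\dQ$-vector space whose restriction to $W^k$ is $\dQ$-multilinear for every positive subspace $W$. Then $\kappa$ extends to a $\dQ$-multilinear map $\tilde\kappa$ on $V^k$, which is invariant under every isometry of $V$ that preserves $\kappa$.
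\end{lem}

\begin{proof}
All inequalities are taken at $v_0$. Given a tuple $x=(x_i)_i$, we call a tuple $a=(a_i)_i$ of the same length \emph{large for $x$} if the $a_i$ are orthogonal to each other and to all $x_j$, and
\[
(a_i,a_i)>\sum_{j,j'}|(x_j,x_{j'})|\quad\text{for all }i.
\]
A subspace of $V$ of dimension $n$ contains a positive subspace of dimension $n-2$. Since $d\geq4k+2$, all the large tuples required below exist.

For a set $I$ of indices, let $x_I$ be obtained from $x$ by replacing $x_i$ with $0$ for $i\notin I$. If $a$ is large for $x$, then the Gram matrix of $a+x_I$ is diagonally dominant, hence positive definite. For $x\in V^k$ we may thus put
\[
\tilde\kappa(x)\coloneqq\sum_{I\subseteq\{1,\dots,k\}}(-1)^{k-|I|}\kappa(a+x_I).
\]

We first show that this is independent of $a$. Let $a'$ be another large tuple. Comparing both with a third one, we may assume that every $a_i$ is orthogonal to every $a'_j$. We can then exchange the entries one at a time, say $a_1$ for $a'_1$. Fix $u_j\in\{a_j,a_j+x_j\}$ for $j\geq2$, and put $f=\kappa(\,\cdot\,,u_2,\dots,u_k)$. Each of the families
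\[
(a_1+x_1,\,a'_1,\,u_2,\dots,u_k),\qquad(a'_1+x_1,\,a_1,\,u_2,\dots,u_k)
\]
spans a positive subspace. Therefore
\[
f(a_1+x_1)+f(a'_1)=f(a_1+a'_1+x_1)=f(a'_1+x_1)+f(a_1).
\]
So $f(a_1+x_1)-f(a_1)$ is unchanged by the exchange, as claimed.

Next we show additivity, say in the first variable. Let $(a_1,a'_1,a_2,\dots,a_k)$ be large for $(x_1,x'_1,x_2,\dots,x_k)$. Then $(a_1+a'_1,a_2,\dots,a_k)$ is large for $(x_1+x'_1,x_2,\dots,x_k)$. With $f$ as above, positivity of the spans gives
\[
f(a_1+a'_1+x_1+x'_1)=f(a_1+x_1)+f(a'_1+x'_1),\qquad f(a_1+a'_1)=f(a_1)+f(a'_1).
\]
Subtracting and summing over the $u_j$ with signs, we obtain additivity, hence $\dQ$-linearity.

If $x\in V^k_+$, then $x$ and $a$ together span a positive subspace, and multilinearity on it gives $\tilde\kappa(x)=\kappa(x)$. The invariance is clear from the definition.
\end{proof}

Now let $D$ be as in Theorem~\ref{th:reciprocity}. We may work on one component $X^+=\Gamma\backslash\fD^+$.

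By the Borel density theorem, $\Gamma$ is Zariski dense in $\mathrm{Res}_{F/\dQ}\SO(V)$. After extending scalars to $\dC$, the tensor power $V^{\otimes k}$ (taken over $\dQ$) is a sum of representations $\bigotimes_vV_v^{\otimes k_v}$ with $\sum_vk_v=k$. In each of them some $k_v$ is odd and smaller than $d$, so there is no invariant vector. Hence
\begin{equation}\label{eq:invariants}
(V^{\otimes k})^\Gamma=0.
\end{equation}
Moreover $\rH^1(\Gamma,V^{\otimes k})=0$, because $\Gamma$ is a lattice in the simple group $\SO(d-2,2)$ of real rank two \cite[Chapter~IX]{Mar91}.

By the comparison isomorphisms, the geometric cohomology of $X^+$ with coefficients in $\cV^{\otimes k}$ vanishes in degrees $0$ and $1$ in every realization. For the same reason, the geometric class of $D$ vanishes in every realization. The Hochschild--Serre spectral sequence and its Hodge-theoretic analogue now show that $D$ has class zero in $\bH^2(X^+,\cV^{\otimes k}(1))$. Thus $D$ has a logarithm $\xi$.

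We show that \emph{every} logarithm $\xi$ of a special divisor with coefficients in $\cV^{\otimes k}$ satisfies $\kappa_z(\xi,e)=0$ for all special $e$. Take $w=(w_1,\dots,w_k)\in V^k_+$, spanning $W$. The section $w_1\otimes\dots\otimes w_k$ over the connected projective variety $Z_W$ is admissible everywhere. By Proposition~\ref{pr:log}(1),
\[
\kappa(w)\coloneqq\kappa_z(\xi,w_1\otimes\dots\otimes w_k)\in\cK
\]
is independent of the point $z$ of $Z_W$.

If $W'$ is any positive subspace, we can compute $\kappa$ on all of $W'^k$ at a single point of $Z_{W'}$. So $\kappa$ is multilinear on $W'^k$. For $\gamma\in\Gamma$, the pairs $(Z_W,w)$ and $(Z_{\gamma W},\gamma w)$ are isomorphic over $X^+$, so $\kappa(\gamma w)=\kappa(w)$. By Lemma~\ref{le:extension}, $\kappa$ comes from a $\Gamma$-invariant linear map $V^{\otimes k}\to\cK$. As $V^{\otimes k}$ is self-dual, \eqref{eq:invariants} forces $\kappa=0$.

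It remains to treat special tensors that are, up to permutation, of the form $q_a\otimes e'$. Let $c_a\colon\cV^{\otimes k}\to\cV^{\otimes(k-2)}$ be the contraction with $q_a$. Then $\kappa_z(\xi,q_a\otimes e')=\kappa_z(c_a\xi,e')$, and $c_a\xi$ is a logarithm of the special divisor $c_aD$. We conclude by induction on the odd integer $k$. This proves Theorem~\ref{th:reciprocity}.

\section{Motivic cohomology and height pairing}\label{ss:5}

In this section we put logarithms in a form that does not refer to supports. The construction is modelled on Arakelov motivic cohomology \cite{HS15}.

The $\ell$-adic and Hodge realizations of motivic sheaves are exact functors of stable $\infty$-categories, compatible with the six operations \cite{CD16,Tub25}. So for a relative Chow motive $\rM$ over a smooth variety $X$, we have a functorial map of complexes
\[
\RG_{\rm mot}(X,\rM)\to\RG_{\rm abs}(X,\rM).
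\]
The source computes motivic cohomology $\rH^\bullet$, and the target computes $\bH^\bullet$. As before, we pass to the limit over $K$ and tensor with $\dC$. Let $\widehat\RG(X,\rM)$ be the homotopy fibre, with cohomology $\widehat\rH^\bullet$. Since $\rH^1(\pt,\dQ(1))=\Qb^\times\otimes\dC$ and $\rH^2(\pt,\dQ(1))=0$, we have
\[
\widehat\rH^2(\pt,\dQ(1))=\cK.
\]

Suppose that $X$ is projective of dimension $n$, with structure map $\pi$, and that $r+r'=n+1$. By Poincar\'e duality, a class $y\in\rH^{2r'}(X,\rM^\vee(r'))$ is a morphism $\pi_*\rM(r)[2r]\to\dQ(1)[2]$ of motives. It induces a map
\[
\widehat\rH^{2r}(X,\rM(r))\to\cK,\qquad\hat\delta\mapsto\hat\delta\cdot y.
\]
By construction, $\zeta_*\hat\delta\cdot y=\hat\delta\cdot\zeta^*y$ for a morphism $\zeta$ of smooth projective varieties. Similar formulae hold for morphisms of coefficients and for cup products with motivic classes.

\begin{lem}\label{le:lift}
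Let $Z\subseteq X$ be closed, and let $\delta_Z\in\rH^{2r}_Z(X,\rM(r))$ have image $\delta\in\rH^{2r}(X,\rM(r))$. Consider lifts $\hat\delta\in\widehat\rH^{2r}(X,\rM(r))$ of $\delta$, and elements $\xi\in\bH^{2r-1}(X\setminus Z,\rM(r))$ whose boundary is the realization of $\delta_Z$. For each $\hat\delta$ there is a $\xi$, and for each $\xi$ there is a $\hat\delta$, such that the two have the same image in $\widehat\rH^{2r}(X\setminus Z,\rM(r))$, up to a universal sign.
\end{lem}

\begin{proof}
The homotopy fibre of $\RG_{{\rm mot},Z}(X)\to\RG_{\rm abs}(X)$ is equal to each of the homotopy fibre products
\[
\RG_{{\rm mot},Z}(X)\times_{\RG_{\rm mot}(X)}\widehat\RG(X),\qquad
\RG_{{\rm mot},Z}(X)\times_{\RG_{{\rm abs},Z}(X)}\RG_{\rm abs}(X\setminus Z)[-1].
\]
Either of the pairs $(\delta_Z,\hat\delta)$ and $(\delta_Z,\xi)$ lifts to a cohomology class of this fibre, and that class yields the other pair. On $X\setminus Z$ the term with support vanishes, which gives the last assertion.
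\end{proof}

\begin{lem}\label{le:point}
Let $r=1$ and $\delta=\sum_i\zeta_{i*}e_i$, where $D=\sum_i(Z_i,e_i)$ is a divisor with motivic coefficients $e_i\in\rH^0(Z_i,\rM)$ and $\zeta_i\colon Z_i\to X$. Let $\xi$ be a logarithm of $D$, and let $\hat\delta$ correspond to it by Lemma~\ref{le:lift}. If $z\in X$ and $e\in\rH^0(z,\rM^\vee)$ has admissible realization, then $\hat\delta\cdot z_*e=\pm\kappa_z(\xi,e)$.
\end{lem}

\begin{proof}
Choose a smooth affine curve $C\subseteq X$ through $z$ with $C\setminus z$ disjoint from $|D|$, and a function $t$ on $C$ with divisor $z$. Cup product with $t$, followed by the residue at $z$, is a morphism from the motive of $C\setminus z$ with coefficients in $\rM$ to the fibre $\rM_z$. With the usual sign, it induces $z^*$ on classes coming from $C$, and $z^\sharp$ on $\bH^1(C\setminus z,\rM(1))$. So $z^*\hat\delta$ is, up to sign, the image of $z^\sharp(\xi|_{C\setminus z})$. Now pair with $e$.
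\end{proof}

\begin{proposition}\label{pr:height}
If $\delta$ has a lift $\hat\delta$ with $\hat\delta\cdot y=0$, then Beilinson's height pairing of $\delta$ and $y$ vanishes whenever it is defined, for any choice of auxiliary primes.
\end{proposition}

\begin{proof}
The motive $\rM$ is a summand of a Tate twist of the motive of a smooth projective scheme $A$ over $X$, and the pairing is that of $A$. So we may assume that $\delta$ and $y$ are classes of cycles $Z_1$ and $Z_2$ on $A$, and by the moving lemma that these are disjoint. Lemma~\ref{le:lift} gives a class $\xi$ on $A\setminus|Z_1|$ that bounds $Z_1$. Restricting it to $Z_2$ and taking the trace, we get $\xi(Z_2)\in\bH^1(\pt,\dQ(1))$, whose image in $\cK$ is $\pm\hat\delta\cdot y=0$. So $\xi(Z_2)$ is the Kummer class of some $\alpha\in K^\times\otimes\dC$, for a number field $K$.

The local index at a place $w$ of $K$ is defined when the classes of both cycles vanish locally at $w$. It is then obtained by evaluating any local class bounding $Z_1$ on $Z_2$, and applying $\log|\cdot|_w$; see \cite{Bei87} and \cite[Appendix~B]{LL21}. At a place of good reduction it agrees with the intersection number. Using the localization of $\xi$, we find that it equals $\log|\alpha|_w$, up to a sign independent of $w$. The product formula finishes the proof.
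\end{proof}

\section{Numerical modularity over unitary Shimura varieties}\label{ss:6}

Let $\dV$ be an incoherent totally positive definite hermitian space of rank $m$ over $\bA_E$. Let $X=X_L$ be its Shimura variety, of dimension $m-1$. For $m\geq2$, this is the unitary case of \S\ref{ss:3} with $V^\infty=\dV^\infty$. Put $H_\infty=\rU(\dV_\infty)$, a compact group. Let $G_r$ be the quasi-split unitary group in $2r$ variables, with Siegel parabolic subgroup $P_r$. We fix splitting characters, so that $G_r(\bA_F)$ acts on $\sS(\dV^r)$.

We recall the motives of \cite{Liu26b} in the form that we need. Over $\Qb$, and after a finite \'etale base change, $X$ is a moduli space of abelian schemes $A$ with an action of $E$, relative to a CM abelian variety $A_0$ \cite{RSZ20}. The standard motive is $\rM=\Hom_E(\mathrm h_1(A_0),\mathrm h_1(A))$. It carries a perfect hermitian pairing, and its realization is $\cV$. Its components $\rM_u$, for $u\colon E\to\dC$, are evenly finite-dimensional of dimension $m$, hence killed by $\bigwedge^{m+1}$ \cite[\S9]{AK02}. By the invariant theory of $\GL_m$, they define a tensor functor $\rho\mapsto\rM_\rho$ on finite-dimensional complex representations of $H_\infty$. For $\rho$ of highest weight $\lambda$, we get $\rM_\lambda$.

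Let $W\subseteq\dV^\infty$ be an $E$-subspace on which the form is $E$-valued and totally positive definite; we again call it \emph{positive}. Fix an isometric embedding $W\to\dV_\infty$, and let $\dV_W$ be the orthogonal complement of $W$ in $\dV$. We have the special morphism $\zeta_W\colon X_W\to X$, where $X_W$ is the Shimura variety of $\dV_W$ of level $L\cap\rU(\dV_W^\infty)$. Over $X_W$, the vectors of $W$ are quasi-homomorphisms $A_0\to A$. This splits $\zeta_W^*\rM$ as the orthogonal sum of $W$ and the standard motive of $X_W$. Hence $\zeta_W^*\rM_\rho$ is the motive attached to the restriction of $\rho$ to $H_{W,\infty}=\rU(\dV_{W,\infty})$, and a vector $e\in\rho^{H_{W,\infty}}$ defines a section of it.

Let $c\in\rH^2(X,\dQ(1))$ be the Chern class of the dual tautological bundle.

\begin{definition}\label{de:null}
A \emph{special class} with coefficients in $\rM_\rho$ is a linear combination of classes $c^j\cdot\zeta_{W*}(e|_Z)$, with $W$ and $e$ as above and $Z$ a connected component of $X_W$. A class $\delta\in\rH^{2r}(X,\rM_\rho(r))$ is \emph{null} if it has a lift $\hat\delta$ such that $\hat\delta\cdot y=0$ for every special class $y\in\rH^{2(m-r)}(X,\rM_\rho^\vee(m-r))$.
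\end{definition}

A null class vanishes in all absolute realizations. By Proposition~\ref{pr:height}, it is orthogonal to special classes under the height pairing.

For $x\in\dV^r$, let $T(x)=\frac12((x_i,x_j))_{ij}$ be the moment matrix. Let $\cG_r(\rho)$ be the span of the functions
\[
\dV_\infty^r\to\rho,\qquad x\mapsto P(x)\exp\Big(2\pi i\sum_v\tr(T(x)\tau)_v\Big),
\]
where $P$ is an $H_\infty$-equivariant polynomial map and $\tau$ lies in the hermitian upper half space. This space is stable under $G_r(F_\infty)$. Call $x\in(\dV^\infty)^r$ \emph{positive} if its $E$-span $W_x$ is positive. For $\phi=\phi^\infty\otimes\phi_\infty\in\sS((\dV^\infty)^r)^L\otimes\cG_r(\rho)$ and $T\in\Herm_r(F)$, put
\[
Z_T(\phi)\coloneqq\sum_x\phi^\infty(x)\cdot c^{r-\dim W_x}\cdot\zeta_{W_x*}(\phi_\infty(x))\in\rH^{2r}(X,\rM_\rho(r)).
\]
This is a finite sum over the $L$-orbits of positive $x$ with $T(x)=T$, and $\phi_\infty(x)$ is evaluated through $W_x\to\dV_\infty$. Take for $P$ the pluriharmonic polynomial maps to the representation of highest weight $\lambda$, as in \cite[\S3]{Liu26a}, and $\tau=i$. Then $g\mapsto\sum_TZ_T(\omega(g)\phi)$ is Liu's function $Z^\lambda(\phi^\infty)_L$, up to the twist by the splitting character.

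\begin{theorem}\label{th:unitary}
Let $l$ be a linear functional on $\rH^{2r}(X,\rM_\rho(r))$ that vanishes on null classes. For every $\phi\in\sS((\dV^\infty)^r)^L\otimes\cG_r(\rho)$, the series
\[
g\mapsto\sum_Tl(Z_T(\omega(g)\phi))
\]
converges absolutely and is an automorphic function on $G_r(F)\backslash G_r(\bA_F)$.
\end{theorem}

The proof occupies \S\ref{ss:7}. For pluriharmonic $P$ the series is holomorphic, of weight and level independent of $l$. As such modular forms span a finite-dimensional space, Theorem~\ref{th:intro} follows. In particular, for a holomorphic cusp form $\varphi$ of the corresponding weight, the Petersson product of $Z^\lambda(\phi^\infty)_L$ with $\varphi$ is a well-defined special class modulo null classes. We denote it by $\overline\Theta{}^\lambda_{\phi^\infty}(\varphi)$.

\begin{corollary}\label{co:aipf}
Suppose that $r=1$, $m=2$ and $\lambda\neq0$, in the setting of \cite[\S1.2]{Liu26b}. Let $\pi$ be a holomorphic tempered cuspidal automorphic representation of $G_1(\bA_F)$ of weight $\lambda$. For all holomorphic forms $\varphi_1,\varphi_2$ in $\pi$ and all $\phi_1^\infty,\phi_2^\infty\in\sS(\dV^\infty)$,
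\[
\big\langle\overline\Theta{}^\lambda_{\phi_1^\infty}(\varphi_1),\overline\Theta{}^\lambda_{\phi_2^\infty}(\varphi_2)\big\rangle_\lambda
=\frac{L'(\frac12,\pi)}{b_2(0)}\cdot C(\lambda)\cdot
\mathfrak Z^\natural_{\rm fin}\big((\varphi_1,\varphi_2),\phi_1^\infty\otimes\overline{\phi_2^\infty}\big).
\]
Here the normalized height pairing, the nonzero constants $b_2(0)$ and $C(\lambda)$, and the normalized doubling zeta integral are those of \cite[Conjecture~1.2]{Liu26b}.
\end{corollary}

\begin{proof}
In this case the height pairing is defined on all classes and is complex valued \cite[Remark~1.3]{Liu26b}. By Theorem~\ref{th:unitary} and Proposition~\ref{pr:height}, the pairing of $Z^\lambda(\phi_1^\infty)(g_1)$ with $Z^\lambda(\phi_2^\infty)(g_2)$ defines a $G_1(\bA_F^\infty)^2$-equivariant map from all of $\sS((\dV^\infty)^2)$ to cusp forms. By the uniqueness in \cite[Theorem~1.5]{Liu26b}, it extends the kernel that Liu constructs on a subspace. So the formula holds on that subspace, by \cite[Theorem~1.6]{Liu26b}.

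Both sides of the formula are equivariant. For generic $\pi^\infty$, an equivariant functional is determined by its restriction to Liu's subspace \cite[\S1.2]{Liu26b}. Tempered representations of $G_1$ are generic, so the corollary follows.
\end{proof}

\section{Proof of Theorem~\ref{th:unitary}}\label{ss:7}

We first record some permanence properties.

\begin{lem}\label{le:stable}
Null classes are preserved by morphisms $\rM_\rho\to\rM_{\rho'}$ coming from $H_\infty$-equivariant maps, by multiplication by $c$, and by $\zeta_{W*}$.
\end{lem}

\begin{proof}
By the projection formulae of \S\ref{ss:5}, it suffices to see that the adjoint operations preserve special classes. This is clear for the first two.

For the third, recall that the components of $X_W\times_XX_{W'}$ are special subvarieties. They are uniformized by loci $\fD_W\cap\fD_{W'}=\fD_{W+W'}$, for suitable rational representatives of $W$ and $W'$. The intersection is clean, and its excess bundle is a sum of $\dim(W\cap W')$ copies of the dual tautological bundle; compare \cite{Kud97,YZZ09}. By the excess intersection formula \cite{DJK21}, $\zeta_W^*\zeta_{W'*}e$ is the sum, over these components, of the pushforward of the restriction of $e$ multiplied by a power of $c$. This is a special class on $X_W$.
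\end{proof}

\begin{lem}\label{le:harmonic}
For given $\dV$ and $r$, it suffices to prove the theorem when $\phi_\infty$ is given by a pluriharmonic $P$.
\end{lem}

\begin{proof}
After translating by $G_r(F_\infty)$, we may assume that $\tau=i$. By \cite{KV78}, an equivariant polynomial map is a sum of products of a polynomial in $T(x)$ and an equivariant pluriharmonic map. Multiplication by the entries of $T(x)$ is the action of the Lie algebra of the unipotent radical of $P_r$. The lemma follows, as the Fourier series of a holomorphic modular form can be differentiated term by term.
\end{proof}

We prove the theorem by induction on $r$, for all $\dV$ and $\rho$ together. If $m=1$, every $Z_T$ is zero. So we may assume $m\geq2$.

Suppose first that $r=1$. By Lemmas~\ref{le:stable} and~\ref{le:harmonic}, we may assume that $\rM_\rho$ has realization $\cU_b$ and that $P(x)=[x^{\otimes b}]$. If $b=0$, the series is already modular in the Chow group \cite{Liu11}.

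Let $b\neq0$. A special class of top degree is a combination of classes $z_*e$, with $z$ a point of some $X_W$ and $e$ invariant under $H_{W,\infty}$. At each real place, this group is transitive on the spheres of $\dV_{W,\infty}$. So an invariant symmetric tensor is a polynomial in vectors of $W$ and the tensors $q_a$. In other words, $e$ is special in the sense of Definition~\ref{de:special}. By Lemma~\ref{le:point}, the motivic class of a null divisor is therefore a null class. Theorem~\ref{th:genus_one} now gives convergence and invariance under $\SL_2(F)$.

In every genus, the definition gives
\begin{equation}\label{eq:parabolic}
Z_T(\omega(n(\beta))\phi)=Z_T(\phi),\qquad Z_T(\omega(m(a))\phi)=Z_{T[a]}(\phi)
\end{equation}
for the unipotent and Levi elements $n(\beta)$ and $m(a)$ of $P_r(F)$. Here $T[a]$ is defined by $T(xa)=T(x)[a]$. Since $P_1(F)$ and $\SL_2(F)$ generate $G_1(F)$, the case $r=1$ is proved.

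From now on, let $r\geq2$.

\begin{lem}\label{le:jacobi}
Let $1\leq s<r$ and $T'\in\Herm_s(F)$. The sum of $l(Z_T(\phi))$ over those $T$ with upper left block $T'$ converges absolutely. It is unchanged if $\phi$ is replaced by $\omega(\gamma)\phi$, for $\gamma\in G_{r-s}(F)$ acting on the last $r-s$ variables.
\end{lem}

\begin{proof}
Write $x=(x',x'')$. Only finitely many $L$-orbits of $x'$ contribute. Fix one, and put $W=W_{x'}$. Then $x$ is positive if and only if $x''=w+x_0$ with $w\in W^{r-s}$ and $x_0\in(\dV_W^\infty)^{r-s}$ positive. Moreover,
\[
T(x)=T(x',w)+\begin{pmatrix}0&0\\0&T(x_0)\end{pmatrix}.
\]
Expanding $P$ in monomials of $w$, we can therefore write $\phi(x',w+x_0)$ as a finite sum $\sum_j\phi_{1j}(w)\phi_{2j}(x_0)$. Here $\phi_{1j}$ is a scalar Schwartz function on $(W\otimes_F\bA_F)^{r-s}$. The function $\phi_{2j}$ is of the type considered in the theorem, for the space $\dV_W$, the genus $r-s$, and the restriction of $\rho$ to $H_{W,\infty}$.

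The contribution of $x'$ is then
\[
\sum_j\Big(\sum_{w\in W^{r-s}}\phi_{1j}(w)\Big)\Big(\sum_{T_0}l_W(Z_{T_0}(\phi_{2j}))\Big),\qquad
l_W\coloneqq l(c^{s-\dim W}\cdot\zeta_{W*}(-)).
\]
The first factor is a theta series, invariant under $G_{r-s}(F)$. By Lemma~\ref{le:stable}, $l_W$ vanishes on null classes. So the second factor converges and is invariant, by the induction hypothesis.
\end{proof}

Put $\Gamma_r=G_r(O_F)$. We use the following case of the main theorem of \cite{Rau26}.

\begin{theorem}[Raum]\label{th:raum}
Let $k$ be an integer, and $\varrho$ a finite-dimensional representation of $\Gamma_r$ that is trivial on a congruence subgroup. Let $f$ be a formal series with coefficients in $\varrho$. Suppose that $f$ is formally invariant under $\Gamma_r\cap P_r(F)$ in parallel weight $k$ and type $\varrho$, and that its Fourier--Jacobi coefficients of every cogenus $1\leq s<r$ are Jacobi forms of that weight and type. Then $f$ is the expansion of a holomorphic hermitian modular form.
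\end{theorem}

It remains to pass to vector-valued weights. The equivariant pluriharmonic maps to $\rho$ form a finite-dimensional space, which determines a holomorphic automorphy factor $\sigma$ \cite{KV78}. Let $P$ run over this space, and let $\phi^\infty$ run over the span of the $\Gamma_r$-translates of a given function. The numbers $l(Z_T(\phi))$ then form a formal series $f$ of weight $\sigma$ and of some type $\varrho$. By \eqref{eq:parabolic} and Lemma~\ref{le:jacobi}, it satisfies the two hypotheses of Theorem~\ref{th:raum}, with $\sigma$ in place of $k$.

Fix a point $\tau_0$ and a neat congruence subgroup, and put $N=\dim\sigma$. The automorphic line bundle of parallel weight is ample on the Baily--Borel compactification. So for some large $k$ there are holomorphic modular forms $h_1,\dots,h_N$ of weight $\sigma^\vee\otimes\det^k$ whose values at $\tau_0$ are linearly independent. Together with its $\Gamma_r$-translates, each $h_j$ is a modular form for $\Gamma_r$ of an induced type. Contracting this form with $f$ gives a formal series of parallel weight $k$ to which Theorem~\ref{th:raum} applies. Hence each $\langle f,h_j\rangle$ is a modular form.

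By Cramer's rule, $\Delta f$ is a modular form for $\Delta=\det(h_1,\dots,h_N)$, and $\Delta(\tau_0)\neq0$. By Lemma~\ref{le:division}, $f$ converges. Since $\phi^\infty$ was arbitrary, the series in Theorem~\ref{th:unitary} converges absolutely for pluriharmonic $P$ and every $g$. By \eqref{eq:parabolic} and Lemma~\ref{le:jacobi}, it is left invariant under $P_r(F)$ and $G_1(F)$, which together generate $G_r(F)$. In view of Lemma~\ref{le:harmonic}, Theorem~\ref{th:unitary} is proved.

\end{document}
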